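\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\title{Positive traces, non-formal star products\\ and the unitary dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse to the orbit method for connected Lie groups $G$ with
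$\g=[\g,\g]$, in particular for all semisimple ones. Call an action of $G$ on a
factor locally compact if smoothing over $G$ becomes a compact operator after a
cut-off. This is a noncommutative form of transitivity. We show that an action
is locally compact if and only if the factor is of type~I. Hence the ergodic
locally compact actions are classified by the full projective unitary dual of
$G$. The group need not be compact, the action need not be proper, and no trace
is assumed. As an application, every invariant non-formal star product with
positive trace on a homogeneous space of $G$, which has trivial center and
satisfies a necessary decay condition, is the symbol calculus of a projective
unitary representation.
\end{abstract}

\section{Introduction}

Deformation quantization was proposed as an autonomous formulation of quantum
theory \cite{bffls}. For a Lie group $G$ this leads to the program of star
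representations \cite{fronsdal}, reviewed in \cite{sternheimer}: one should be
able to recover the unitary representations of $G$ from invariant star products
on coadjoint orbits, without introducing operators beforehand.

The link with Hilbert spaces is provided by positive traces. Bieliavsky,
Bordemann, Gutt and Waldmann \cite{bbgw} attach a trace of the BCH star product
on $\g^*$ to each embedded coadjoint orbit. For compact $G$ and a regular orbit
they deform it into a positive trace. Its GNS representation is the left regular
representation of a star product on the orbit, the commutant consists of the
right multiplications, and $G$ acts unitarily. All this holds for formal power
series. When the deformation parameter is a number, the same structure is a
Hilbert algebra with an action of $G$, and it generates a von Neumann algebra
$M$. Uniqueness of the trace, which is characteristic of the symplectic case,
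then means that $M$ is a factor.

The success of the program depends on the type of this factor. If
$M=B(\mathfrak H)$, then $G$ acts through a projective unitary representation on
$\mathfrak H$. If $M$ is of type II or III, there is no such underlying
Hilbert space. The noncommutative tori show that the second case does occur for
Abelian groups.

Many invariant non-formal products have been constructed, see
e.g.~\cite{bds,bg,schmitt}, but little seems to be known about which factors
are possible. H{\o}egh-Krohn, Landstad and St{\o}rmer \cite{hls} proved that an
ergodic action of a \emph{compact} group has finite multiplicities and preserves
a finite trace. Gabriel and Grensing \cite{gg} deduced finite summability for
compact Lie groups. Wassermann \cite{wassermann} proved that the ergodic actions
of $\mathrm{SU}(2)$ are on algebras of type I. From this Rieffel
\cite{rieffel89} concluded that the sphere has no invariant strict deformation
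quantization, and he asked for general obstructions
\cite[Question~15]{rieffel98}. For non-compact groups, Enstad and Wendt \cite{ew}
obtained orthogonality relations when the action is integrable and preserves a
given trace. For $M=B(\mathfrak H)$ integrability singles out the
square-integrable representations. It therefore misses the principal and
complementary series.

In this article we determine the factor for every connected Lie group with
$\g=[\g,\g]$. The only assumption on the action is a local compactness property
which classically expresses transitivity. Theorem~\ref{thm:main} states that $M$
is then of type I. Thus the noncommutative homogeneous spaces of $G$ with trivial
center correspond bijectively to \emph{all} irreducible projective unitary
representations. In the non-compact case there is in general no invariant state
and no isotypic decomposition, and the types $\mathrm{II}_\infty$ and III have
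to be excluded.

The proof rests on positivity. Schatten norms are monotone on completely
positive maps, so a Harnack inequality on $G$ limits the rate at which such a map
can acquire high frequencies. On the other hand, $\g=[\g,\g]$ forces high
frequencies to occur with large multiplicity. Playing a trace bound against
multiplicity is an idea of Sarnak and Xue \cite{sx}, and its iteration under
squaring is modelled on the flattening arguments of Bourgain and Gamburd
\cite{bourgain}. The Gram matrix in Sect.~\ref{sec:summable} is an approximate
version of the one behind the multiplicity bound of \cite{hls}.

We proceed as follows. Sect.~\ref{sec:actions} fixes the notation and states the
main theorem. In Sect.~\ref{sec:trace} we construct the trace, and in
Sect.~\ref{sec:summable} we improve compactness to a Hilbert--Schmidt estimate.
Sect.~\ref{sec:flat} treats the squaring of completely positive maps. In
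Sect.~\ref{sec:gns} we apply this to almost central vectors of the GNS
representation and finish the proof. Sect.~\ref{sec:star} contains the
consequences for star products.

\section{Locally compact actions}
\label{sec:actions}

Throughout, $G$ is a connected Lie group of dimension $d>0$ with $\g=[\g,\g]$.
Then $d\ge3$, and $G$ is unimodular and equal to its commutator subgroup. We fix
a basis $X_1,\dots,X_d$ of $\g$ and the left-invariant metric for which it is
orthonormal. The distance from $g$ to the identity is denoted by $|g|$, so
$|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$. The letter $C$ denotes constants which may
change from line to line.

In a unitary representation $\pi$ we write $X_i$ also for the skew-adjoint
generators, and we put
\[
  \Delta=-\sum\nolimits_i X_i^2,\qquad \Phi_R=\exp(-\Delta/R^2),\qquad
  \Pi_I=1_I(\Delta^{1/2}).
\]
The operator $\Phi_R$ maps into the smooth vectors and equals $\pi(h_R)$, where
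the probability density $h_R$ is the heat kernel at time $R^{-2}$ \cite{nelson}.
Since the Ricci curvature of $G$ is bounded, the Harnack inequality of Li and Yau
\cite{liyau} gives
\begin{equation}\label{eq:harnack}
  h_{R'}\le C\,(R'/R)^{2d}\,h_R\qquad(1\le R\le R').
\end{equation}
A bounded set of vectors is \emph{equicontinuous} if $\pi(g)\xi\to\xi$ uniformly
on it as $|g|\to0$. In that case $\Phi_R\xi\to\xi$ uniformly as $R\to\infty$.

Let $\alpha$ be a continuous action of $G$ on a von Neumann algebra $M$. All
preduals are assumed separable. The standard form $L^2(M)$ is an $M$-bimodule
and carries a canonical unitary representation $\pi$ implementing $\alpha$. Each
normal state $\omega$ is represented by a unique vector $\xi_\omega$ of the
positive cone, and
\begin{equation}\label{eq:ps}
  \|\xi_\omega-\xi_{\omega'}\|^2\le\|\omega-\omega'\|,\qquad
  \|x\xi_\omega\|=\|\xi_\omega x^*\|,
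\end{equation}
see \cite{haagerup}. If $\tau$ is an invariant faithful normal semifinite trace,
then $L^2(M)$ is its GNS space and $\pi(g)$ extends $\alpha_g$. We write
$\Ad_v\xi=v\xi v^*$ and $\alpha_f=\int f(g)\alpha_g\,dg$. For $y\in M$ and for
an operator $S$ on $L^2(M)$ we set
\[
  \Lip(y)=\sup_g\frac{\|\alpha_g(y)-y\|}{|g|},\qquad
  \Lip(S)=\sup_g\frac{\|\pi(g)S\pi(g)^{-1}-S\|}{|g|}.
\]
An element $y$ is called \emph{continuous} or \emph{smooth} if
$g\mapsto\alpha_g(y)$ is so in norm. By Fourier inversion, smooth functions of
smooth self-adjoint elements are smooth.

We call the action \emph{locally compact} if there is a continuous element
$a\neq0$ such that
\begin{equation}\label{eq:lc}
  \Ad_a\,\pi(f)\ \text{is a compact operator on $L^2(M)$ for all $f\in L^1(G)$.}
\end{equation}
This is a weak form of the local compactness required of non-unital spectral
triples \cite{cgrs}.

\begin{example}\label{ex:lc}\hfill
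\begin{enumerate}
\item The action on $L^\infty(G/H)$ is locally compact for every closed subgroup
  $H$. Indeed, the fundamental vector fields span each tangent space, so
  \eqref{eq:lc} holds for $a\in C_c(G/H)$ by Rellich's lemma.
\item Every continuous action on $B(\mathfrak H)$ is given by a continuous
  projective unitary representation. It is locally compact, since a projection
  $a$ of rank one is continuous and $\Ad_a$ has rank one.
\end{enumerate}
\end{example}

\begin{theorem}\label{thm:main}
  Let $G$ be a connected Lie group with $\g=[\g,\g]$. An action of $G$ on a
  factor $M$ is locally compact if and only if $M$ is of type~{\rm I}.
\end{theorem}

An action on $B(\mathfrak H)$ is ergodic, i.e.\ fixes only the scalars, exactly
when the projective representation is irreducible. For simply connected
semisimple $G$, projective representations lift uniquely to unitary ones
\cite{bargmann}. This gives the following classification.

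\begin{corollary}\label{cor:dual}
  The conjugacy classes of ergodic locally compact actions of $G$ on factors
  correspond bijectively to the equivalence classes of irreducible projective
  unitary representations of $G$. If $G$ is semisimple and simply connected,
  they are parametrized by the unitary dual $\widehat G$.
\end{corollary}

\begin{remark}
  The hypothesis $\g=[\g,\g]$ cannot be dropped: the action of $\mathbb R^2$ on
  the $\mathrm{II}_1$ factor of an irrational rotation satisfies \eqref{eq:lc}
  with $a=1$. For compact $G$ every ergodic action satisfies \eqref{eq:lc} with
  $a=1$, by \cite{hls}. In this special case the theorem says that a compact
  connected semisimple Lie group acts ergodically on no $\mathrm{II}_1$ factor,
  as shown for $\mathrm{SU}(2)$ in \cite{wassermann}.
\end{remark}

In view of Example~\ref{ex:lc} only one implication has to be proved. Until the
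end of Sect.~\ref{sec:gns} we therefore fix a locally compact action on a factor
$M$.

\begin{lemma}\label{lem:smooth}
  Some smooth positive element $a_1\ne0$ satisfies \eqref{eq:lc}.
\end{lemma}
\begin{proof}
  If $a$ satisfies \eqref{eq:lc}, so does $a_0=a^*a/\|a\|^2$. Choose a smooth
  $b$ with $0\le b\le1$ and $\|b-a_0\|\le1/100$, and put $r=1_{[1/2,1]}(b)$. For
  $\xi=r\xi r$ we have $\|\Ad_b\xi\|\ge\|\xi\|/4$, whence
  $\|\Ad_{a_0}\xi\|\ge\|\xi\|/5$. Let $a_1\neq0$ be a non-negative smooth
  function of $b$ with $ra_1=a_1$. The image of the unit ball under
  $\Ad_{a_1}\pi(f)$ is an equicontinuous subset of $rL^2(M)r$. As
  $\Ad_{a_0}\Phi_R$ is compact for all $R$, the operator $\Ad_{a_0}$ maps this
  set to a precompact one. By the lower bound it is itself precompact.
\end{proof}

We choose three \emph{cut-offs} $e,e',a$. They are smooth $[0,1]$-valued
functions of $a_1$, vanishing near $0$ and equal to $1$ near $\|a_1\|$, with
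$e'e=e$ and $ae'=e'$. Let $p_0$ and $p$ be the support projections of $e$ and
$e'$. Then
\[
  0\ne e\le p_0\le e'\le p\le a\le 1 .
\]
Since $a\in Ma_1$, the element $a$ satisfies \eqref{eq:lc}.

\section{Existence of the trace}
\label{sec:trace}

Put $\epsilon=1/100$. Fix a probability density $f\in C_c^\infty(G)$ such that
$\|\alpha_g(a)-a\|\le\epsilon$ and $\|\alpha_g(e^2)-e^2\|\le\epsilon/4$ for
$g\in\supp f$. Our first lemma turns strong convergence into a norm estimate.

\begin{lemma}\label{lem:escape}
  If $0\le q_n\le1$ and $q_n\to0$ strongly, then
  $\limsup\|p\,\alpha_f(q_n)\,p\|\le1-\epsilon$.
\end{lemma}
\begin{proof}
  Otherwise, along a subsequence, there are normal states $\omega_n$ with
  $\omega_n(p)=1$ and $\omega_n(\alpha_f(q_n))\ge1-\epsilon$. Also
  $\omega_n(\alpha_f(a))\ge1-\epsilon$. Let $\xi_n$ represent
  $\omega_n\circ\alpha_f$. Then $q_n\xi_n$, $a\xi_n$ and $\xi_na$ all lie within
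  $\sqrt\epsilon$ of $\xi_n$. By \eqref{eq:ps} the $\xi_n$ are equicontinuous, so
  $\|\Phi_R\xi_n-\xi_n\|\le\sqrt\epsilon$ for some $R$ and all $n$. Hence
  $\|\Ad_a\Phi_R(q_n\xi_n)\|\ge1-4\sqrt\epsilon>0$. This is impossible, because
  $q_n\xi_n\to0$ weakly and $\Ad_a\Phi_R$ is compact.
\end{proof}

The next inequality, of Nash type, replaces the lower bound for the volume of
small balls.

\begin{lemma}\label{lem:nash}
  Let $\varphi$ be a faithful normal state or semifinite trace with
  $\varphi\circ\alpha_g\le C\varphi$ locally uniformly in $g$. If $y\in pMp$ and
  $\Lip(y)\le\Lambda\|y\|$ with $\Lambda\ge1$, then
  $\|y\|^2\le C\Lambda^d\varphi(yy^*)$.
\end{lemma}
\begin{proof}
  Let $\|y\|=1$ and $s=yy^*$, so $\Lip(s)\le2\Lambda$. Choose at most
  $C\Lambda^d$ points $g_i\in(\supp f)^{-1}$ such that each $g\in\supp f$
  satisfies $|gg_i|\le\epsilon/(8\Lambda)$ for some $i$. Put
  $h=\sum_i\alpha_{g_i}(s)$ and $q=h(\epsilon/4+h)^{-1}$. Operator monotonicity
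  gives $q\ge(1-\epsilon/4)\alpha_{g_i}(s)$ for every $i$. Therefore
  $\alpha_g(q)\ge s-\epsilon/2$ on $\supp f$, and
  $\|p\alpha_f(q)p\|\ge1-\epsilon/2$. Positive contractions with
  $\varphi(q_n)\to0$ tend to $0$ strongly. So by Lemma~\ref{lem:escape},
  $\varphi(q)$ is bounded below by a positive constant independent of $y$ and
  $\Lambda$. Finally, $\varphi(q)\le4\varphi(h)/\epsilon\le C\Lambda^d\varphi(s)$.
\end{proof}

\begin{proposition}\label{prop:trace}
  The factor $M$ has an invariant faithful normal semifinite trace $\tau$, and
  $\tau(p)<\infty$.
\end{proposition}
\begin{proof}
  Suppose that $M$ is of type III. Averaging a faithful normal state against a
  multiple of $\exp(-\kappa|g|)$, with $\kappa$ large, gives a state $\varphi$ as
  in Lemma~\ref{lem:nash}. Thus
  \begin{equation}\label{eq:nashlinear}
    \|y\|^2\le C\Lambda^d\varphi(yy^*)+\Lambda^{-2}\Lip(y)^2
    \qquad(y\in pMp,\ \Lambda\ge1).
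  \end{equation}
  Let $n=8/\epsilon$. There are isometries $v_1,\dots,v_n\in M$ with orthogonal
  ranges and $ev_i=v_i$. Smoothing them with an approximate identity of $G$
  gives smooth contractions $u_i$, which tend $*$-strongly to $v_i$. By the
  Schwarz inequality, $\sum u_iu_i^*\le1$. The element $z=\sum u_i^*e^2u_i\le n$
  tends strongly to $n$. By Lemma~\ref{lem:escape} we can fix the $u_i$ so that
  $p\alpha_f(z)p\ge(n\epsilon/2)p$.

  Consider the elements $y=e\,\alpha_g(u_i)\,e'\in p_0Mp$, and let $\int$ denote
  the sum over $i$ and the integral against $f(g)\,dg$. They have uniformly
  bounded Lipschitz constants, and
  \[
    \int yy^*\le1,\qquad
    \int y^*p_0y\ \ge\ e'\bigl(\alpha_f(z)-n\epsilon/4\bigr)e'\ \ge\ 2p_0 .
  \]
  For the words $w=y_1\cdots y_m$ it follows that $\int ww^*\le1$ and
  $\int w^*w\ge2^mp_0$. The sequence $F(m)=\int\|w\|^2$ is submultiplicative.
  Hence $\lambda=\lim F(m)^{1/m}\ge2$, and
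  $\lambda^m\le F(m)\le C_\theta(\theta\lambda)^m$ for each $\theta>1$. By the
  Leibniz rule,
  \[
    \int\Lip(w)^2\le Cm\sum_{j=1}^mF(j-1)F(m-j)\le C_\theta\, m^2(\theta\lambda)^m .
  \]
  Integrating \eqref{eq:nashlinear} with $\Lambda=\theta^m$ gives
  $\lambda^m\le C\theta^{dm}+C_\theta m^2\theta^{-m}\lambda^m$. For $\theta^d<2$
  and large $m$ this is a contradiction.

  So $M$ is semifinite. Its trace $\tau$ is rescaled by a homomorphism
  $G\to\mathbb R_{>0}$, which must be trivial. If finite projections $r_n$
  increase to $1$, Lemma~\ref{lem:escape} gives
  $p\alpha_f(r_n)p\ge(\epsilon/2)p$ for large $n$. Thus $\tau(p)<\infty$.
\end{proof}

From now on $\|\cdot\|_s$ is the norm of $L^s(M,\tau)$. With $\varphi=\tau$,
Lemma~\ref{lem:nash} gives
\begin{equation}\label{eq:nash}
  \|y\|^{d+2}\le C\bigl(\|y\|+\Lip(y)\bigr)^d\,\|y\|_2^2\qquad(y\in pMp).
\end{equation}
Let $\mathcal A$ be the weakly dense $*$-algebra of smooth elements which lie in
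$L^2(M)$ together with all their derivatives. Proposition~\ref{prop:trace}
applies to every choice of cut-offs, so all cut-offs have finite support
projections. If $b$ is a cut-off with $ab=a$, then differentiating $a=ab^k$ fewer
than $k$ times shows $a\in\mathcal A$. Likewise $e,e'\in\mathcal A$.

We fix a sequence $b_1,b_2,\dots$ of self-adjoint elements of $\mathcal A$ which
contains $e$, is stable under the derivations $X_i$, and spans a weakly dense
subspace of $M$.

\begin{lemma}\label{lem:full}
  For some $n_0$ one has
  $p\le C\,p\,\alpha_f\bigl(\sum_{j\le n_0}b_je^4b_j\bigr)\,p$.
\end{lemma}
\begin{proof}
  Let $z_n=\sum_{j\le n}b_je^4b_j$. Since $M$ is a factor, the $z_n$ have no
  common kernel. So $q_n=(1+nz_n)^{-1}$ tends to $0$ strongly. Now use
  $1-q_n\le nz_n$ and Lemma~\ref{lem:escape}.
\end{proof}

\section{Summability}
\label{sec:summable}

An operator on $L^2(M)$ is \emph{completely positive} if, applied entrywise, it
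preserves the positive cone of $L^2(M_n(M))$ for all $n$. Such operators form a
closed convex cone which is stable under products and adjoints. It contains all
$\Ad_v$ and $\pi(g)$. We denote the Schatten norms of operators by
$\|\cdot\|_{(\ell)}$.

\begin{lemma}\label{lem:monotone}
  If $S_1$ and $S_2-S_1$ are completely positive, then
  $\|S_1\|_{(\ell)}\le\|S_2\|_{(\ell)}$ for $\ell=2$ and for $\ell\in4\mathbb N$.
  In particular, for these $\ell$ and completely positive $S$,
  \begin{equation}\label{eq:doubling}
    \|S\Phi_{R'}\|_{(\ell)}\le C\,(R'/R)^{2d}\,\|S\Phi_R\|_{(\ell)}
    \qquad(1\le R\le R').
  \end{equation}
\end{lemma}
\begin{proof}
  Let $S_2$ be Hilbert--Schmidt and let $r$ be a finite projection. On the
  algebraic tensor product of $rMr$ and its opposite algebra define
  $\varphi_i(x\otimes y)=\tau(S_i(x)y)$. Complete positivity gives
  $0\le\varphi_1(z^*z)\le\varphi_2(z^*z)$. The norm of $\varphi_i$ as a functional
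  on $L^2(\tau\otimes\tau)$ is $\|\Ad_rS_i\Ad_r\|_{(2)}$. Thus $\varphi_2$ is
  normal on the von Neumann tensor product, with a density $k_2\in L^2$. The
  dominated functional $\varphi_1$ is given by an operator in the commutant of
  the GNS representation of $\varphi_2$. So it is normal too, and its density
  satisfies $0\le k_1\le k_2$. Hence $\|k_1\|_2\le\|k_2\|_2$, and $r\uparrow1$
  gives the case $\ell=2$. For $\ell\in4\mathbb N$ apply this case to
  $(S_i^*S_i)^{\ell/4}$. Finally, \eqref{eq:doubling} follows from
  \eqref{eq:harnack}.
\end{proof}

To use this lemma we need these norms to be finite.

\begin{proposition}\label{prop:hs}
  The operator $\Ad_e\Phi_1$ is Hilbert--Schmidt.
\end{proposition}
\begin{proof}
  By Lemma~\ref{lem:full} there are multiples $v_j$ of $e^2b_j$, $j\le n_0$, with
  $p\,\alpha_f(\sum v_j^*v_j)\,p\ge p$. Define
  \[
    Jx=\sum_j\int f(g)\,v_j\,\alpha_g^{-1}(e'xe')\,v_j^*\,dg,\qquad
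    J'x=e'\,\alpha_f\Bigl(\sum_j v_j^*xv_j\Bigr)\,e' .
  \]
  These maps are transposes of each other. We have $Jx=p_0(Jx)p_0$, and
  $\tau(Jx)\ge\tau(x)$ if $x=p_0xp_0\ge0$.

  Both maps are bounded on $L^2(M)$. They send the unit ball of $M$ to elements
  of $pMp$ with bounded norm and bounded Lipschitz constant. So \eqref{eq:nash}
  gives $\|Jq\|,\|J'q\|\le C\tau(q)^{1/(d+2)}$ for projections $q$. Put
  $s=2(d+2)$. Writing a positive $x$ as $\int_0^\infty1_{(t,\infty)}(x)\,dt$ and
  using Chebyshev's inequality, we see that $J$ and $J'$ are bounded from
  $L^s(pMp)$ to $pMp$. By duality and interpolation \cite{px}, $J$ maps
  $L^r(pMp)$ to $L^{r'}(pMp)$ whenever $1/r-1/r'=1/s$. Hence $J^{d+2}$ maps
  $L^1(pMp)$ to $L^2(pMp)$.

  Put $N=d+3$ and $k=2dN$. Let $H$ be the Hilbert space of those
  $x\in p_0L^2(M)p_0$ for which $\|x\|_H=\|(1+\Delta)^{k/2}x\|_2$ is finite. As
  $f$ and the $v_j$ are smooth, $J^N:L^1(pMp)\to H$ is bounded. The inclusion
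  $H\to L^2(M)$ is compact by \eqref{eq:lc}. Let $\sigma_1\ge\sigma_2\ge\cdots$ be
  its singular values. Choose corresponding vectors $x_i$, orthonormal in
  $L^2(M)$, with $\|x_i\|_H=\sigma_i^{-1}$. For $R\ge1$ let $n=n(R)$ be the
  number of $\sigma_i\ge R^{-k}$. Then $\|\Delta^{1/2}x_i\|_2\le R$ for $i\le n$.
  We estimate the positive $n\times n$ matrix
  \[
    \Gamma=\bigl(J^N(x_i^*x_j)\bigr)_{i,j\le n}
  \]
  in two ways, using the trace $\Tr\otimes\tau$.

  The matrix $\Gamma_0=(x_i^*x_j)$ has trace $n$, its support has trace at most
  $\tau(p)$, and $\|\alpha_g(\Gamma_0)-\Gamma_0\|_1\le2nR|g|$. Therefore $\Gamma$
  has trace at least $n$. Moreover it is an average over $(\supp f)^N$ of positive
  matrices whose supports have bounded trace, and the integrand is
  $CnR$-Lipschitz in $L^1$. Replace the integrand by a step function with
  $CR^{dN}$ values, making an error of at most $n/2$ in $L^1$. The support $Q$ of
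  the resulting sum has trace at most $CR^{dN}$, and $Q\Gamma$ has trace at least
  $n/2$. By the Cauchy--Schwarz inequality,
  \begin{equation}\label{eq:gram}
    n^2\le CR^{dN}\|\Gamma\|_2^2 .
  \end{equation}
  On the other hand, every $y\in H$ satisfies
  $\|y\|_2^2\le\sum_{l\le n(\sqrt R)}|\langle y,x_l\rangle|^2+R^{-k}\|y\|_H^2$.
  We can write $\langle J^Nz,x_l\rangle=\tau(zc_l)$ with $\|c_l\|\le C$. By
  Bessel's inequality,
  $\sum_{i,j}|\tau(x_i^*x_jc_l)|^2\le\sum_j\|x_jc_l\|_2^2\le Cn$. Hence
  \[
    \|\Gamma\|_2^2\le Cn\cdot n(\sqrt R)+Cn^2R^{-k}.
  \]
  Together with \eqref{eq:gram} this gives $n(R)\le CR^{dN}n(\sqrt R)$ for large
  $R$. By iteration $n(R)\le CR^{3dN}$, i.e.\ $\sigma_i\le Ci^{-2/3}$. So the
  inclusion of $H$ is Hilbert--Schmidt, and $\Ad_e\Phi_1$ factors through it.
\end{proof}

We now replace $a_1$ by $e$ and choose $e,e',a,f$ and the $b_j$ anew.
Sect.~\ref{sec:trace} remains valid for the new choices. By \eqref{eq:doubling}
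we have in addition
\begin{equation}\label{eq:weyl}
  \|\Ad_a\Phi_R\|_{(2)}\le CR^{2d}\qquad(R\ge1).
\end{equation}

\section{Positivity and the loss of high frequencies}
\label{sec:flat}

In this section all constants depend only on $G$ and the basis of $\g$. We use
two elementary facts. First, if $A$ is self-adjoint and $Q$ is its spectral
projection above a gap of length $\eta$ in the spectrum, then
\begin{equation}\label{eq:gap}
  \|(1-Q)BQ\|\le\|[A,B]\|/\eta .
\end{equation}
Second,
\begin{equation}\label{eq:duhamel}
  \|[X_i,\Phi_R]\|\le C,\qquad \|[S,\Phi_R]\|\le C\Lip(S)/R .
\end{equation}
This follows from Duhamel's formula and $\|X_i\exp(-t\Delta)\|\le t^{-1/2}$.
Indeed, $[X_i,\Delta]$ is quadratic in the $X_j$, and
$[\Delta,S]=-\sum_j(X_j[X_j,S]+[X_j,S]X_j)$ as a form, where
$\|[X_j,S]\|\le\Lip(S)$.

The following lemma is the essential use of $\g=[\g,\g]$. It says that almost
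invariant subspaces of small dimension have low frequency.

\begin{lemma}\label{lem:quasi}
  Let $P$ be a projection of rank at most $n$ onto a space of smooth vectors,
  where $n\ge1$. If $\|(1-P)X_iP\|\le\kappa$ for all $i$, then
  $\|\Delta^{1/2}P\|\le C(n+\kappa)^2$.
\end{lemma}
\begin{proof}
  Put $A_i=PX_iP$ and $m=\max_i\|A_i\|=\|A_l\|$. It suffices to bound $m$, and we
  may assume $m>\kappa^2$. We have
  \begin{equation}\label{eq:almostrep}
    \bigl\|[A_i,A_j]-P[X_i,X_j]P\bigr\|\le2\kappa^2,
  \end{equation}
  so $\|[A_i,A_j]\|\le Cm$. One of the Hermitian matrices $\pm\im A_l$ has largest
  eigenvalue $m$. Its spectrum has a gap of length $m/(2n)$ inside $[m/2,m]$. Let
  $Q\neq0$ be the spectral projection above this gap. By \eqref{eq:gap},
  $\|(1-Q)A_iQ\|\le Cn$. Since $[QA_iQ,QA_jQ]$ is traceless, we get
  $|\Tr(Q[A_i,A_j])|\le Cn^2\rank Q$. Now $X_l$ is a linear combination of the
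  $[X_i,X_j]$. Thus \eqref{eq:almostrep} yields
  \[
    (m/2)\rank Q\le|\Tr(QA_l)|\le C(n^2+\kappa^2)\rank Q. \qedhere
  \]
\end{proof}

From now on we fix
\[
  \ell=8d,\qquad \gamma=\frac1{4\ell+10},\qquad \delta=\frac1{40\,d\,\ell}.
\]

\begin{lemma}\label{lem:decay}
  Let $\Phi=\exp(-t\Delta)$ with $t>0$, and let $\Lambda\ge1$. Let $S$ be a
  contraction with $\Lip(S)\le\Lambda$ and $\|S\Phi\|_{(\ell)}^\ell\le\Lambda$.
  Then for $0<\theta<1$ and $R>0$,
  \[
    \|S\Phi\,\Pi_{(R,\infty)}\|\le\theta+C\Lambda^4\theta^{-2\ell-4}/R .
  \]
\end{lemma}
\begin{proof}
  The operator $T=\Phi S^*S\Phi$ has at most $n=C\Lambda\theta^{-\ell}$
  eigenvalues $\ge\theta^2/2$. So its spectrum has a gap of length
  $\theta^2/(2n+2)$ in $[\theta^2/2,\theta^2]$. Let $P$ be the spectral
  projection above the gap. Its range consists of smooth vectors, and
  $\|S\Phi(1-P)\|\le\theta$. By \eqref{eq:duhamel} we have
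  $\|[X_i,T]\|\le C\Lambda$, so $\|(1-P)X_iP\|\le C\Lambda n\theta^{-2}$ by
  \eqref{eq:gap}. Lemma~\ref{lem:quasi} gives
  $\|P\,\Pi_{(R,\infty)}\|\le\|\Delta^{1/2}P\|/R
  \le C\Lambda^4\theta^{-2\ell-4}/R$.
\end{proof}

We call a completely positive contraction $S$ on $L^2(M)$ \emph{$R$-small} if
\[
  \Lip(S)\le R^\delta,\qquad \|S\Phi_1\|_{(2)}\le R^\delta,\qquad
  \|S\Phi_R\|_{(\ell)}\le R^\delta .
\]
This property improves under squaring.

\begin{proposition}\label{prop:flat}
  There is $R_*>1$ with the following property. If $R\ge R_*$, $S$ is $R$-small
  and $R'=R^{1+\delta}$, then $S^2$ is $R'$-small and
  \begin{equation}\label{eq:flat}
    \|S\,\Pi_{(R,R']}\|\le4R^{-\gamma},\qquad
    \|S^2\Phi_{R'}\|_{(\ell)}\le3\|S\Phi_R\|_{(\ell)}+1 .
  \end{equation}
\end{proposition}
\begin{proof}
  Let $\Phi=\Phi_{\sqrt2R'}$, so that $\Phi^2=\Phi_{R'}$. By \eqref{eq:doubling},
  \[
    \|S\Phi\|_{(\ell)}\le CR^{(2d+1)\delta},\qquad \|S\Phi\|_{(2)}\le CR^{3d}.
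  \]
  Note that $(2d+1)\delta<1/(10\ell)<\gamma$. For large $R$,
  Lemma~\ref{lem:decay} therefore applies with $\Lambda=R^{1/10}$ and
  $\theta=R^{-\gamma}$. It gives $\|S\Phi\,\Pi_{(R,\infty)}\|\le2R^{-\gamma}$. As
  $\Phi\ge1/2$ on the range of $\Pi_{(R,R']}$, the first inequality follows.

  For the second one, put $Z=S[S,\Phi]\Phi$ and write
  \[
    S^2\Phi^2=S\Phi\,\Pi_{[0,R]}\,S\Phi+S\Phi\,\Pi_{(R,\infty)}\,S\Phi+Z .
  \]
  In the norm $\|\cdot\|_{(\ell)}$ the first term is at most
  $\|S\Pi_{[0,R]}\|_{(\ell)}\le3\|S\Phi_R\|_{(\ell)}$. The second is at most
  $CR^{(2d+1)\delta-\gamma}$. For the third we have $\|Z\|\le C/R$ by
  \eqref{eq:duhamel}, and $\|Z\|_{(2)}\le2\|S\Phi\|_{(2)}$. Hence
  $\|Z\|_{(\ell)}^\ell\le\|Z\|^{\ell-2}\|Z\|_{(2)}^2\le CR^{2-2d}$. The last two
  terms thus tend to $0$ as $R\to\infty$, which proves \eqref{eq:flat}. Finally,
  $\Lip(S^2)\le2R^\delta$, and $3R^\delta+1\le R'^{\,\delta}$ for large $R$.
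\end{proof}

\section{Almost central vectors in the GNS representation}
\label{sec:gns}

To start the iteration we need an $R$-small operator of norm one. We obtain it
from the resolvent of a form which measures how far a vector of $L^2(M)$ is from
being central.

Let $\mathcal B$ be the projective tensor product of $M$ and its opposite
algebra. This Banach algebra acts on $L^2(M)$ by $(u\otimes v)x=uxv$, and
$G\times G$ acts on it by isometric automorphisms. Let
$\mathcal K\subset\mathcal B$ be the closed convex cone generated by the
$v\otimes v^*$. It is stable under products, and its elements act by completely
positive operators.

\begin{proposition}\label{prop:seed}
  Let $\nu\in\mathbb N$. For all sufficiently large $R$ there is
  $K\in\mathcal K$, of class $C^\nu$ for $G\times G$, with
  $K=(p\otimes p)K(p\otimes p)$, which acts on $L^2(M)$ as a self-adjoint
  $R$-small operator $S$ with $\|S\|=1$.
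\end{proposition}
\begin{proof}
  Put
  \[
    L=\sum_jc_j\int_G\exp(-\kappa|g|)\,
      \bigl(\alpha_g(b_j)\otimes1-1\otimes\alpha_g(b_j)\bigr)^2\,dg .
  \]
  The volume of balls in $G$ and the norm of the adjoint representation grow at
  most exponentially. So we can choose $\kappa$ large, and then $c_j>0$ small,
  such that $L$ is a $C^\nu$ element of $\mathcal B$ and
  $\sum c_j\|b_j\|_2^2<\infty$. For self-adjoint $b$ and $s>0$, the element
  $\exp(-s(b\otimes1-1\otimes b)^2)$ is a Gaussian average of the
  $\exp(\im rb)\otimes\exp(-\im rb)$. By the Lie--Trotter formula $\exp(-sL)$
  lies in $\mathcal K$ and has norm at most $1$. Hence for $t>0$ the resolvent
  $Q_t=(t+L)^{-1}$ exists, lies in $\mathcal K$, and is of class $C^\nu$.

  The form
  \[
    E_t(x)=\langle(t+L)x,x\rangle
    =t\|x\|_2^2+\sum_jc_j\int\exp(-\kappa|g|)\,\|[\alpha_g(b_j),x]\|_2^2\,dg
  \]
  satisfies
  \begin{equation}\label{eq:energy}
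    E_t(\pi(g)x)\le\exp(\kappa|g|)\,E_t(x),\qquad
    \|[\alpha_g(b_j),x]\|_2\le C_j\,E_0(x)^{1/2},
  \end{equation}
  the second estimate holding locally uniformly in $g$. It is the Sobolev
  inequality for the function $g\mapsto[\alpha_g(b_j),x]$, whose left-invariant
  derivatives are functions of the same form. By the Leibniz rule it extends to
  products of such elements. We define
  \[
    \lambda_t=\|\Ad_eQ_t\Ad_e\|=\sup_{x\ne0}\frac{\|exe\|_2^2}{E_t(x)},\qquad
    S_t=\lambda_t^{-1}\Ad_e\,Q_t\,\Ad_e .
  \]
  If finite projections $r_n$ increase to $1$, then $E_0(r_n)\to0$ by dominated
  convergence, while $er_ne\to e^2$. Hence $\lambda_t\to\infty$ as $t\to0$. We
  consider only those $t$ with $\lambda_t\ge1$. Clearly $0\le S_t\le1$ and
  $\|S_t\|=1$. Since $S_t=\Ad_aS_t\Ad_a$, the norms $\|S_t\Phi_1\|_{(2)}$ are
  bounded by \eqref{eq:weyl}.

  Next we bound $\Lip(S_t)$ independently of $t$. Lemma~\ref{lem:full} gives
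  \[
    \|ex\|_2^2\le C\sum_{j\le n_0}\int f(g)\,\|\alpha_g(e^2b_j)\,ex\|_2^2\,dg .
  \]
  Here
  $\alpha_g(e^2b_j)\,ex=\alpha_g(e)x\alpha_g(e)\cdot\alpha_g(b_j)e
  +\alpha_g(e)\,[\alpha_g(eb_j)e,x]$.
  So \eqref{eq:energy} yields $\|ex\|_2^2\le C\lambda_tE_t(x)$. Applying
  \eqref{eq:energy} again, we get the same bound for $xe$, and then for
  $x\alpha_g(e)$ with $|g|\le1$. From
  \[
    (\Ad_{\alpha_g(e)}-\Ad_e)x=(\alpha_g(e)-e)\,x\alpha_g(e)+ex\,(\alpha_g(e)-e)
  \]
  we conclude that $\|(\Ad_{\alpha_g(e)}-\Ad_e)Q_t^{1/2}\|\le C|g|\lambda_t^{1/2}$
  for $|g|\le1$. By \eqref{eq:energy}, the operator $\pi(g)Q_t\pi(g)^{-1}$ lies
  between $\exp(-\kappa|g|)Q_t$ and $\exp(\kappa|g|)Q_t$. These two facts give
  $\Lip(S_t)\le C$.

  Now let $S_0$ be a weak limit of $S_t$ along a sequence $t\to0$. We claim that
  $S_0$ has rank at most one. For a unit vector $\xi$ write $S_t\xi=ex_te$, where
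  $x_t=\lambda_t^{-1}Q_t\Ad_e\xi$. Then $E_0(x_t)\le\lambda_t^{-1}$. For $c=b_j$
  it follows from \eqref{eq:energy} that
  \[
    e^2c\,(ex_te)-(ex_te)\,ce^2=e\,[ece,x_t]\,e\longrightarrow0 .
  \]
  Thus $\eta=S_0\xi$ satisfies $e^2c\,\eta=\eta\,ce^2$ for $c=b_j$, and hence for
  all $c\in M$. Since $M$ is a factor, the algebraic tensor product of $M$ and
  its opposite acts faithfully on $L^2(M)$ \cite[Sect.~IV.4]{takesaki}. If $r$ is
  a projection such that $r\eta$ and $\eta r$ are bounded, we therefore get
  $re^2\otimes\eta r=r\eta\otimes e^2r$. Letting $r\uparrow1$ shows
  $\eta\in\mathbb Ce^2$, as claimed.

  The operator $\Ad_a\Phi_R^2\Ad_a$ is of trace class, and $S_t^2\le S_t$. So the
  claim implies, for every $R\ge1$,
  \[
    \limsup_{t\to0}\|S_t\Phi_R\|_{(\ell)}^2
    \le\limsup_{t\to0}\Tr\bigl(S_t\Ad_a\Phi_R^2\Ad_a\bigr)\le1 .
  \]
  Hence $S_t$ is $R$-small if we first choose $R$ large and then $t$ small. We
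  take $K=\lambda_t^{-1}(e\otimes e)Q_t(e\otimes e)$.
\end{proof}

We fix $k=d(d+2)$, $\nu=4k$, some $R\ge R_*$, and $K,S$ as in the proposition.
Constants may now depend on these choices. The next lemma extracts from $S^m$ a
single element of $M$, with a loss that is only polynomial in $m$.

\begin{lemma}\label{lem:kraus}
  For every $m\ge1$ there is $y\in pMp$ such that $S^m-\Ad_y$ is completely
  positive, $\Lip(y)\le Cm$, and $\|y\|\ge C^{-1}m^{-4d-1}$.
\end{lemma}
\begin{proof}
  Sending $u\otimes v$ to the operator $x\mapsto\tau(pvp\,x)\,pup$ defines a
  bounded map from $\mathcal B$ to the trace class operators on $L^2(M)$. The
  image $\rho$ of $K^m\in\mathcal K$ is positive. Write
  $\rho=\sum_n\langle\,\cdot\,,v_n\rangle v_n$ with orthogonal $v_n\neq0$ and
  decreasing eigenvalues $\mu_n=\|v_n\|_2^2$. Each $v_n=\mu_n^{-1}\rho v_n$ is
  obtained by applying a bounded functional to the second factor of $K^m$. So
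  $v_n$ belongs to $pMp$ and is of class $C^\nu$ in norm.

  Let $D$ be a product of $j\le2k$ of the $X_i$. By the Leibniz rule and
  $\|S\|=1$, the element $(D\otimes D)K^m$ acts on $L^2(M)$ with norm at most
  $Cm^{2j}$. As $M$ is a factor, this operator norm is a $C^*$-norm on the
  algebraic tensor product. It therefore dominates the spatial norm
  \cite[Sect.~IV.4]{takesaki}. For $\varphi=\tau(z\,\cdot)$ with $z$ smooth in
  $L^1(M)\cap L^2(M)$, integration by parts gives
  \[
    \sum_n|\varphi(Dv_n)|^2=(\varphi\otimes\varphi^*)\bigl((D\otimes D)K^m\bigr)
    \le Cm^{2j}\|\varphi\|^2 ,
  \]
  where $\varphi^*(x)=\overline{\varphi(x^*)}$. Such $\varphi$ are dense in the
  predual. Hence every finite sum $v=\sum t_nv_n$ with $\sum|t_n|^2\le1$
  satisfies
  \begin{equation}\label{eq:ellipsoid}
    \|Dv\|\le Cm^j .
  \end{equation}
  In particular $\mu_n\le C$ and $\|v_n\|+\Lip(v_n)\le Cm$. Since $v=av$ and
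  $a\in\mathcal A$, we also get $\|\Delta^kv\|_2\le Cm^{2k}$.

  For $v$ in the span of $v_1,\dots,v_n$ this gives
  $\|\Delta^kv\|_2\le Cm^{2k}\mu_n^{-1/2}\|v\|_2$. With
  $r=Cm\mu_n^{-1/(4k)}\ge1$ we thus have $\|\Pi_{(r,\infty)}v\|_2\le\|v\|_2/2$,
  and so $\|\Ad_a\Pi_{[0,r]}v\|_2\ge\|v\|_2/2$. Now \eqref{eq:weyl} shows
  $n\le Cr^{4d}$, that is, $\mu_n\le Cm^{4k}n^{-(d+2)}$. By \eqref{eq:nash},
  \[
    \|v_n\|\le Cm^{4d+1}/n .
  \]
  Hence $\sum_n\Ad_{v_n}$ converges in norm. Its sum is $S^m$. Indeed, for
  $x,z\in M\cap L^2(M)$ the form $(u,v)\mapsto\tau(zuxv)$ is bounded on
  $L^2(M)\times L^2(M)$, so its value on $K^m$ is determined by $\rho$. Let $y$
  be one of the $v_n$ with largest norm. Then
  \[
    1=\|S^m\|\le\sum_n\min\bigl(\|y\|,\,Cm^{4d+1}/n\bigr)^2\le Cm^{4d+1}\|y\| .
    \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Put $R_j=R^{(1+\delta)^j}$ and $m=2^j$. Then $R_j$ grows faster than every
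  power of $m$. By Proposition~\ref{prop:flat} and induction, $S^m$ is
  $R_j$-small and $\|S^m\Phi_{R_j}\|_{(\ell)}\le C3^j$. Take $y$ from
  Lemma~\ref{lem:kraus} and put $s=y^*y/\|y\|^2$. This is a positive element of
  $pMp$ of norm one. By Lemma~\ref{lem:monotone},
  \begin{equation}\label{eq:poly}
    \Lip(s)+\|\Ad_s\Phi_{R_j}\|_{(\ell)}\le Cm^C .
  \end{equation}

  For $i\ge0$ let $\phi_i:\mathbb R\to[0,1]$ be an affine rescaling of one fixed
  smooth step function, equal to $0$ below $1/2-2^{-i-2}$ and to $1$ above
  $1/2-2^{-i-3}$. Put $T_i=\Ad_{\phi_i(s)}$. These are completely positive
  contractions with
  \[
    T_{i+1}=T_{i+1}T_i^2,\qquad T_i=T_i\Ad_a,\qquad \Lip(T_i)\le C2^i\Lip(s),
  \]
  the last estimate following from Fourier inversion. We fix $j$ so large that
  $\Lip(T_i)$ and $\|T_i\Phi_1\|_{(2)}$ are at most $R_{j+i}^\delta$ for all $i$,
  and that $T_0$ is $R_j$-small. This is possible by \eqref{eq:poly}, because
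  $\phi_0(s)=us$ with $\|u\|\le4$. If $T_i$ is $R_{j+i}$-small, then $T_i^2$ is
  $R_{j+i+1}$-small by Proposition~\ref{prop:flat}, and hence so is $T_{i+1}$.
  Thus $T_i$ is $R_{j+i}$-small for all $i$.

  The projection $q=1_{[1/2,1]}(s)$ is non-zero, and $\Ad_q=\Ad_qT_i$ for all
  $i$. By \eqref{eq:flat},
  \[
    \|\Ad_q\Pi_{(R_n,\infty)}\|\le4\sum_{i\ge n}R_i^{-\gamma}\longrightarrow0
    \qquad(j\le n\to\infty).
  \]
  Each $\Ad_q\Pi_{[0,R_n]}$ is compact by \eqref{eq:weyl}. So $\Ad_q$, the
  orthogonal projection onto $L^2(qMq)$, is compact. Therefore $qMq$ is
  finite-dimensional, and $M$ is of type I.
\end{proof}

\section{Star products on homogeneous spaces}
\label{sec:star}

Let $\OO=G/H$ carry an invariant measure. The main example is a coadjoint orbit
with its Liouville measure. By an \emph{invariant non-formal star product} we
mean a $G$-invariant Hilbert algebra structure $\star$ on a dense invariant
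subspace $\mathcal S\subseteq L^2(\OO)$. Thus $\star$ is associative, complex
conjugation is an involution, left multiplications are bounded, the products span
a dense subspace, and
\[
  \int_\OO(u\star v)\,w=\int_\OO u\,(v\star w).
\]
The left multiplications generate a von Neumann algebra $M$ with
$L^2(M)=L^2(\OO)$. It has the positive trace
$\tau(\overline u\star u)=\int_\OO|u|^2$, see \cite[Chap.~VI, VII]{takesaki}.
This is the non-formal counterpart of the GNS representation of
\cite[Sect.~6]{bbgw}.

We call $\star$ \emph{non-degenerate} if $M$ has trivial center. We call it
\emph{localized} if for some continuous $a\ne0$ in $M$, for instance in
$\mathcal S$, the functions $a\star x\star\overline a$ vanish uniformly at
infinity:
\begin{equation}\label{eq:localized}
  \inf_{B\ \mathrm{compact}}\ \sup_{\|x\|_2\le1}\
  \int_{\OO\setminus B}|a\star x\star\overline a|^2=0 .
\end{equation}
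The pointwise product is localized, and so is every product on a compact $\OO$.

\begin{theorem}\label{thm:star}
  Let $G$ be connected with $\g=[\g,\g]$, and let $\star$ be an invariant
  non-formal star product on $\OO$. The following are equivalent.
  \begin{enumerate}
  \item The product $\star$ is non-degenerate and localized.
  \item There are a projective unitary representation $\sigma$ of $G$ on a
    Hilbert space $\mathfrak H$, a constant $c>0$, and a linear bijection $\Op$
    from $L^2(\OO)$ onto the Hilbert--Schmidt operators on $\mathfrak H$ with
    \begin{align*}
      \Op(u\star v)&=\Op(u)\Op(v), & \Op(\overline u)&=\Op(u)^*,\\
      \Op(g\cdot u)&=\sigma(g)\Op(u)\sigma(g)^{-1}, &
      \int_\OO\overline u\,v&=c\,\Tr\bigl(\Op(u)^*\Op(v)\bigr).
    \end{align*}
  \end{enumerate}
  In this case $\sigma$ is determined by $\star$ up to equivalence.
\end{theorem}
\begin{proof}
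  Assume the first statement. For compact $B$ the operator $1_B\pi(f)$ is compact
  by Rellich's lemma. Taking adjoints in \eqref{eq:localized} shows that
  $\Ad_{a^*}\pi(f)$ is a norm limit of the operators $\Ad_{a^*}1_B\pi(f)$. So the
  action is locally compact, and $M\cong B(\mathfrak H)$ by
  Theorem~\ref{thm:main}. The action determines $\sigma$, and $\tau$ is a multiple
  of $\Tr$. The induced isomorphism of GNS spaces is $\Op$. Conversely, the
  second statement gives $M\cong B(\mathfrak H)$, and \eqref{eq:localized} holds
  for a projection $a$ of rank one.
\end{proof}

\begin{corollary}\label{cor:exist}
  The space $\OO$ carries a non-degenerate localized invariant star product if
  and only if $L^2(\OO)\cong\sigma\otimes\overline\sigma$ for a projective
  unitary representation $\sigma$ of $G$.
\end{corollary}
\begin{proof}
  Necessity is contained in the theorem. Conversely, use the equivalence to
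  transport the product of Hilbert--Schmidt operators. It remains to match the
  transported adjoint $J_2$ with the complex conjugation $J_1$. The unitary
  $U=J_1J_2$ commutes with $G$ and satisfies $J_1UJ_1=U^{-1}$. So $J_1$ commutes
  with its spectral projections. A Borel square root $V$ of $U$ then commutes
  with $G$ and satisfies $V^{-1}J_1V=J_2$. We compose the equivalence with $V$.
\end{proof}

\begin{remark}
  If $G$ is semisimple and simply connected, $\sigma$ is an ordinary unitary
  representation. Its generators are affiliated with $M$ and implement the
  fundamental vector fields by commutators. Thus a quantum moment map exists and
  integrates to star exponentials $\sigma(g)\in M$, although neither was assumed.
  The theorem also covers the coadjoint orbits of connected reductive groups,
  since the center acts trivially on them. For positive traces whose inner
  product differs from that of $L^2(\OO)$, one applies Theorem~\ref{thm:main}
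  directly, with \eqref{eq:lc} in place of \eqref{eq:localized}.
\end{remark}

We close with two examples and a question.

\begin{example}
  Let $G$ be semisimple and non-compact with finite center. Let $P$ and $P^-$ be
  opposite minimal parabolic subgroups, and put $H=P\cap P^-$. Then $G/H$ is a
  hyperbolic coadjoint orbit with non-compact isotropy. It is also an open orbit
  of full measure in $G/P\times G/P^-$. A unitary character of $H$ induces
  equivalent representations $\sigma$ from $P$ and from $P^-$ \cite{knapp}, whence
  $\sigma\otimes\overline\sigma\cong L^2(G/H)$. So Theorem~\ref{thm:star} applies
  to these well-known principal series calculi, although their actions are not
  integrable and their traces are infinite.
\end{example}

\begin{example}
  Let $\OO$ be compact and of positive dimension, and suppose that it carries a
  non-degenerate invariant star product. Then \eqref{eq:lc} holds with $a=1$. So
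  $\tau(1)<\infty$ by Proposition~\ref{prop:trace}, and $M$ is a matrix algebra by
  Theorem~\ref{thm:main}. This contradicts $L^2(M)=L^2(\OO)$. In particular, the
  formal products with positive trace on the compact orbits of \cite{bbgw} have
  no non-degenerate invariant non-formal version on all of $L^2(\OO)$.
\end{example}

\begin{question}
  Let $G$ be an arbitrary connected Lie group acting locally compactly on a
  semifinite factor. Is the norm closure of $\mathcal A$ Morita equivalent to
  $\mathbb C$ or to a simple noncommutative torus?
\end{question}

\end{document}
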